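\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dint}{\mathrm{d}}
\newcommand{\gam}{\boldsymbol{\gamma}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\Cr}[1]{(\mathrm{C}_{#1})}
\renewcommand{\L}{\operatorname{L}}
\newcommand{\dTV}{\operatorname{d}_{\rm TV}}
\DeclareMathOperator{\Var}{Var}
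\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\dist}{dist}

\title{Edgeworth expansion on polynomials of independent random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_1,X_2,\dots$ be independent copies of a random variable $X$ with moments of all orders. We prove that the polynomials of degree at most $d$ in the $X_i$ admit Edgeworth expansions of every order, uniformly in their coefficients and in the number of variables, if and only if $(X,X^2,\dots,X^d)$ satisfies a weak Cram\'er condition. The remainder is a power of a gauge that tends to zero exactly when the polynomials are asymptotically normal with vanishing influences. The expansions are multivariate and uniform over convex sets, and under Doeblin's condition they hold in total variation. We also obtain expansions of every order in de Jong's theorem for homogeneous sums, under the classical Cram\'er condition. This carries the results of Mansanarez, Poly and Swan and of Mansanarez from Gaussian to general inputs, which may be singular. The main step is an estimate of the characteristic function at high frequencies, based on an inverse theorem for real tensors.
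\end{abstract}

\maketitle

\section{Introduction}

Cram\'er's theorem expands the law of a normalized sum of independent copies of $X$ to every order in $n^{-1/2}$. It requires only that $X$ have moments and that $\limsup_{|t|\to\infty}|\E e^{\ii tX}|<1$. This paper establishes the corresponding theorem for polynomials of bounded degree.

\medskip

For Gaussian inputs the answer is recent. Mansanarez, Poly and Swan \cite{MPS} obtained expansions of every order on a fixed Wiener chaos $\WW_p$. Mansanarez \cite{M} then treated a centered variable $F=F_1+\dots+F_d$ of unit variance, with $F_p\in\WW_p$, and proved
\begin{equation}\label{eq:M}
\dTV(\prob_F,\gam_{F,2dm})\le C\Bigl(\sum_{p\le q}\Var\Gamma(F_p,F_q)\Bigr)^{m/2}\bigl(\Var\Gamma(F,\L^{-1}F)\bigr)^{1/2}.
\end{equation}
Here $\gam_{F,M}$ is the Gaussian law with Hermite corrections up to degree $M$, and $\L$ and $\Gamma$ are the Ornstein--Uhlenbeck generator and its carr\'e du champ. The introduction of \cite{MPS} singles out multilinear forms and $U$-statistics in general independent variables as the setting where such a theory is missing. That paper obtains a partial result there, under a matching assumption on moments.

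\medskip

The difficulty is one of regularity. An expansion of order $m$ determines the law at a scale that shrinks with $m$, so the characteristic function must be controlled at frequencies that are arbitrarily large powers of the inverse gauge. For sums this follows from factorization, and on Wiener space from integration by parts. A polynomial in variables with a singular law offers neither tool.

\subsection{Asymptotic expansions for nonlinear statistics}

The first-order theory is well developed. De Jong \cite{dJ} proved that a degenerate $U$-statistic of fixed order is asymptotically normal when its fourth cumulant and its maximal influence tend to zero. Rates are given in \cite{NPR,DP}. Invariance principles for polynomials are proved in \cite{MOO}, and in total variation, under Doeblin's condition, in \cite{BC}. The possible limit laws are identified in \cite{HMP}.

At higher order, Bhattacharya and Ghosh \cite{BG} treated smooth functions of a fixed number of sample means, under a joint Cram\'er condition. For more general statistics the known results stop at low order and assume symmetry and a dominant linear part. Bickel, G\"otze and van Zwet \cite{BGZ86} reached a remainder $o(n^{-1})$ for $U$-statistics of degree two, under an eigenvalue condition. Bentkus, G\"otze and van Zwet \cite{BGZ97} reached $O(n^{-1})$ for symmetric statistics, and showed that Cram\'er's condition on the linear part cannot give more. Bloznelis and G\"otze \cite{BlG} reached $O(n^{-1-\nu})$ under an irreducibility condition. These three works allow non-polynomial kernels, which we do not. In exchange we reach every order, and we assume no symmetry, no dominant linear part and no condition on eigenvalues or reducibility.

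\subsection{Main results}

Let $X,X_1,X_2,\dots$ be independent, with a common law $\mu$ that is not a Dirac mass and has moments of all orders. Let $\PP_d$ be the space of real polynomials of total degree at most $d$ in finitely many $X_i$. Let $\E_i$ denote integration in $X_i$, and put $D_i=\mathrm{Id}-\E_i$. A centered $F\in\PP_d$ has the Hoeffding decomposition
\[
F=\sum_{p=1}^dF_p,\qquad F_p=\sum_{|J|=p}F_J,\qquad F_J=\prod_{i\in J}D_i\prod_{i\notin J}\E_i\,F .
\]
We set $\Gamma(F,G)=\sum_i\E_i[D_iF\,D_iG]$ and
\[
\tau(F)=\max_i\E[(D_iF)^2],\qquad \Lambda(F)=\sum_{1\le p\le q\le d}\Var\Gamma(F_p,F_q),\qquad v(F)=\bigl(\Lambda(F)+\tau(F)\bigr)^{1/2}.
\]
For a normalized sum of $n$ terms, $v(F)=n^{-1/2}$. For multilinear forms in Gaussian variables, $\Lambda(F)$ is the sum appearing in \eqref{eq:M}.

A vector $F\in\PP_d^\ell$ is \emph{normalized} if it is centered with identity covariance. We then put $v(F)=\sup_{|\theta|=1}v(\theta\cdot F)$, and we let $\gam_{F,M}$ be the signed measure on $\R^\ell$ with density
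\[
\frac{e^{-|x|^2/2}}{(2\pi)^{\ell/2}}\Bigl(1+\sum_{3\le|\alpha|\le M}\frac{\E[H_\alpha(F)]}{\alpha!}H_\alpha(x)\Bigr),
\]
where the $H_\alpha$ are the Hermite polynomials. For a real polynomial $p$ in one variable, write $\|p\|^2=\Var p(X)$.

\begin{definition}
The law $\mu$ satisfies $\Cr d$ if for every $b>0$ there is $c_b>0$ such that
\[
|\E e^{\ii p(X)}|\le1-c_b\|p\|^{-b}\qquad\text{whenever }\deg p\le d\text{ and }\|p\|\ge1 .
\]
\end{definition}

This is the weak Cram\'er condition of Angst and Poly \cite{AP} for $(X,\dots,X^d)$, required for every exponent. It is implied by the classical Cram\'er condition for that vector. It holds for all $d$ when $\mu$ has an absolutely continuous component, and also when $\mu$ is the Cantor law (Example \ref{ex:C}).

\begin{theorem}\label{thm:main}
Let $d\ge1$. The following assertions are equivalent.
\begin{enumerate}
\item[(i)] The law $\mu$ satisfies $\Cr d$.
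\item[(ii)] For all $\ell,m\ge1$ there is $C=C(\mu,d,\ell,m)$ such that every normalized $F\in\PP_d^\ell$ satisfies, with $M=(3d+1)m$,
\begin{equation}\label{eq:main}
\sup_{A\text{ convex}}\bigl|\P(F\in A)-\gam_{F,M}(A)\bigr|\le C\,v(F)^{m+1}.
\end{equation}
\item[(iii)] For every $m\ge1$ there are $M$ and $C$ such that \eqref{eq:main} holds, over half-lines, for all normalized sums $F=\sum_{i\le n}p(X_i)$ with $\deg p\le d$.
\end{enumerate}
\end{theorem}

Thus interactions between the variables never create an obstruction that is not already present for sums. The next proposition shows that $v(F)$ is an appropriate gauge.

\begin{proposition}\label{prop:gauge}
A normalized sequence $(F^{(n)})$ in $\PP_d$ satisfies $v(F^{(n)})\to0$ if and only if $\tau(F^{(n)})\to0$ and $F^{(n)}\to\mathcal N(0,1)$ in law. Moreover, if $F\in\PP_d$ is normalized and $F=F_p$ for some $p$, then $v(F)^2\le C(|\E F^4-3|+\tau(F))$.
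\end{proposition}

Under Doeblin's condition the expansion holds over all Borel sets.

\begin{theorem}\label{thm:TV}
Suppose that $\mu$ dominates a positive multiple of Lebesgue measure on some interval. Then every normalized $F\in\PP_d^\ell$ satisfies
\[
\dTV(\prob_F,\gam_{F,(3d+1)m})\le C(\mu,d,\ell,m)\,v(F)^{m+1}.
\]
\end{theorem}

For the homogeneous sums considered in \cite{MPS}, a condition on $X$ alone is enough.

\begin{theorem}\label{thm:dJ}
Suppose that $\E X=0$, $\E X^2=1$ and that $\Cr1$ holds, for instance that $\limsup_{|t|\to\infty}|\E e^{\ii tX}|<1$. Then every $F=\sum_{|J|=d}f_J\prod_{i\in J}X_i$ of unit variance satisfies
\[
\sup_{x\in\R}\bigl|\P(F\le x)-\gam_{F,(3d+1)m}((-\infty,x])\bigr|\le C(\mu,d,m)\bigl(|\E F^4-3|+\tau(F)\bigr)^{\frac{m+1}2}.
\]
\end{theorem}

The core of Theorem \ref{thm:main} is the following estimate, which assumes no proximity to the Gaussian law. It has the form of a bound obtained by Malliavin integration by parts, although $\mu$ may be singular.

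\begin{theorem}\label{thm:HF}
Assume $\Cr d$ and let $K\ge1$. There is $C=C(\mu,d,K)$ such that, for every $N\ge2$ and every normalized $F\in\PP_d$ with $\tau(F)\le1/N$,
\[
\sup_{N\le|t|\le N^K}|\E e^{\ii tF}|\le CN^{-K}+\P\bigl(\Gamma(F,F)\le N^{-1/8}\bigr).
\]
\end{theorem}

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects preliminary estimates, and Section \ref{sec:overview} explains the strategy. Low frequencies are treated in Section \ref{sec:low}. Section \ref{sec:inverse} proves the inverse theorem, and Section \ref{sec:high} deduces Theorem \ref{thm:HF}. Theorems \ref{thm:main} and \ref{thm:TV} are proved in Section \ref{sec:proofs}. Section \ref{sec:refine} contains the proofs of Proposition \ref{prop:gauge} and Theorem \ref{thm:dJ}, followed by examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
\begin{itemize}
\item Constants $c,C$ depend on $\mu$, $d$ and fixed parameters such as $m,\ell,K$. They never depend on the polynomial or on the number of variables. A quantity is $O(N^{-\infty})$, or $O(v^\infty)$, if it is $O(N^{-q})$, or $O(v^q)$, for every $q$. We take $K$ to be an integer.
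\item The \emph{order} of a polynomial is the largest number of distinct variables in one of its monomials. Its Hoeffding components of higher index vanish.
\item $\phi_0=1,\phi_1,\dots$ are the orthonormal polynomials of $\mu$.
\item $(X_i')$ is an independent copy of $(X_i)$, and $\E'$ is integration in it. $\Delta_iG$ is the increment of $G$ when $X_i$ is replaced by $X_i'$.
\item From now on $\L=\sum_i\E'\Delta_i=-\sum_iD_i$. This operator is symmetric, and $\L F_p=-pF_p$.
\item For a set $S$ of indices, $\E_S=\prod_{i\in S}\E_i$.
\end{itemize}

\subsection{Polynomials of independent variables}

\begin{lemma}\label{lem:hyper}
Let $W,W_i\in\PP_D$ and $q\ge2$. Then $\|W\|_q\le C_{q,D}\|W\|_1$, and
\[
\Var W\le\sum_i\|D_iW\|_2^2\le D\Var W,\qquad \Bigl\|\sum_iD_iW_i\Bigr\|_2^2\le D\sum_i\|W_i\|_2^2 .
\]
The same holds when the $X_i$ are i.i.d.\ random vectors with moments of all orders.
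\end{lemma}

\begin{proof}
Write $W-\E W=\sum_i\sum_{a\ge1}\phi_a(X_i)W_{i,a}$, where $W_{i,a}\in\PP_{D-1}$ depends on $X_1,\dots,X_{i-1}$. Burkholder's inequality and induction on $D$ give $\|W\|_q\le C\|W\|_2$, and H\"older's inequality then gives the first claim. The others follow from orthogonality and the identity $\sum_iD_iW_i=\sum_J\sum_{i\in J}(W_i)_J$.
\end{proof}

We use the consequence $\P(|W|>N^\varepsilon\|W\|_1)=O(N^{-\infty})$ without further mention. If $F\in\PP_d$ is normalized, then $\sum_i\|D_iF\|_2^2\le d$. Hence, for $l\ge2$,
\begin{equation}\label{eq:jumps}
\sum_i\|\Delta_iF_p\|_q^l\le C\tau(F)^{(l-2)/2}.
\end{equation}
The carr\'e du champ of $\L$ is
\[
\Gamma_{\L}(F,G)=\frac12\sum_i\E'[\Delta_iF\Delta_iG]=\Gamma(F,G)+\frac12\sum_iD_i(D_iF\,D_iG).
\]
With $\sigma_p^2=\E F_p^2$, Lemma \ref{lem:hyper} therefore gives
\begin{equation}\label{eq:GL}
\E\Gamma_{\L}(F_p,F_q)=p\sigma_p^2\delta_{pq},\qquad\|\Gamma_{\L}(F_p,F_q)-\Gamma(F_p,F_q)\|_2\le C\tau(F)^{1/2}.
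\end{equation}

We also need the \emph{box inequality}, which follows from $s$ applications of the Cauchy--Schwarz inequality. If $Z_1,\dots,Z_s$ are independent, each with two independent copies $Z_l^0,Z_l^1$, and $f$ is bounded, then
\begin{equation}\label{eq:box}
|\E f(Z_1,\dots,Z_s)|^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(Z_1^{\omega_1},\dots,Z_s^{\omega_s}),
\end{equation}
where $\mathcal C$ is complex conjugation.

\subsection{The Cram\'er condition}

\begin{lemma}\label{lem:C}
It suffices to check $\Cr d$ for large $\|p\|$. Under $\Cr d$, on polynomials of degree at most $d$, $\|p\|$ is equivalent to the Euclidean norm of the non-constant coefficients. Moreover, for all $b,K>0$ there is $c>0$ such that
\begin{equation}\label{eq:C}
|\E e^{\ii p(X)}|\le\exp\bigl(-cN^{-b}\min(1,\|p\|^2)\bigr)\qquad\text{if }N\ge1\text{ and }\|p\|\le N^K.
\end{equation}
\end{lemma}

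\begin{proof}
For integers $k$ we have $1-\cos kx\le k^2(1-\cos x)$, hence $1-|\E e^{\ii kp(X)}|^2\le k^2(1-|\E e^{\ii p(X)}|^2)$. Suppose that the bound in $\Cr d$ holds for $\|p\|\ge R$. Taking $k=\lceil R/\|p\|\rceil$ gives $1-|\E e^{\ii p(X)}|\ge c\|p\|^2$ for $\|p\|\le R$. This proves the first claim and \eqref{eq:C}.

If $\mu$ had at most $d$ points in its support, interpolation would give polynomials $p$ with $\|p\|$ large and $p(X)\in2\pi\mathbb Z$. So $\|p\|$ vanishes only on constants, and the two norms are equivalent.
\end{proof}

\section{Overview of proof}\label{sec:overview}

For $|t|\le v^{-\kappa}$, with $\kappa$ small, we expand the characteristic function by a spectral recursion. This is the mechanism of \cite{MPS,M}, transposed to Fourier variables and to the jump generator $\L$. It requires no regularity of $\mu$.

At higher frequencies we first freeze most of the variables, which makes $tF$ nearly additive. The remaining interactions are small relative to the additive part, but they can be very large in absolute terms, so they cannot be expanded. Instead we show that, under $\Cr d$, one may give a bounded number of randomly chosen variables a smooth law (Proposition \ref{prop:replace}). Ordinary integration by parts then applies.

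This replacement is proved by induction on the order of the polynomial. If the characteristic function is not negligible, most of the top-order coefficients are close to those of a bounded sum of products of lower-order polynomials (Proposition \ref{prop:inverse}). Fourier inversion turns such products into sums, and the order drops. The products have diagonal terms that the original polynomial may lack, as in $2\sum_{i<j}x_ix_j=(\sum x_i)^2-\sum x_i^2$. This is how the powers of $X$ enter the argument.

Several ideas are borrowed. The use of \eqref{eq:box} is the symmetrization method of G\"otze \cite{G}. The alternative between small bias and low rank is due to Green and Tao \cite{GT} over finite fields, and Viola \cite{V} used a related alternative to lower the degree. Gowers and Karam \cite{GK} treated restricted alphabets in $\mathbb F_p$, where the same diagonal terms appear. Kane \cite{K} proved an inverse theorem for real tensors with Gaussian inputs, and Jin, Kwan, Sauermann and Wang \cite{JKSW} tested tensor rank on random subtensors. Extracting a decomposition from a derivative of a polynomial equation is a technique of Bik, Draisma and Eggermont \cite{BDE}; see also \cite{DK}. The proofs below do not rely on the results of these papers.

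\section{Expansion at low frequencies}\label{sec:low}

\begin{proposition}\label{prop:low}
Let $F\in\PP_d$ be normalized, with $v(F)\le v\le1$. Let $m\ge0$ and $M=(3d+1)m$. Then $|\E H_k(F)|\le C_kv^{m+1}$ for every $k>M$, and
\[
|\E e^{\ii tF}-\widehat\gam_{F,M}(t)|\le Cv^{m+1}(1+|t|)^{(6d+5)(m+1)},\qquad t\in\R.
\]
\end{proposition}

\begin{proof}
\underline{Step 1: a transport equation.} For $\xi\in\R^d$ put $G=\sum_p\xi_pF_p$ and $\mathcal E=\sum_pp\,\xi_p\partial_{\xi_p}$, and define
\[
\psi_W(\xi)=e^{\frac12\sum_p\sigma_p^2\xi_p^2}\,\E[We^{\ii G}],\qquad
B(\xi)=\sum_i\E'\bigl[e^{\ii\Delta_iG}-1-\ii\Delta_iG\bigr]+\sum_pp\sigma_p^2\xi_p^2 .
\]
Since $\L G=-\mathcal EG$, we have $\L e^{\ii G}=-\mathcal Ee^{\ii G}+e^{\ii G}(B-\sum_pp\sigma_p^2\xi_p^2)$. If $\L W=-\lambda W$, the symmetry of $\L$ yields $(\mathcal E-\lambda)\psi_W=\psi_{WB}$.

Now $\partial^\alpha\mathcal E=(\mathcal E+\lambda(\alpha))\partial^\alpha$, where $\lambda(\alpha)=\sum_pp\alpha_p\ge|\alpha|$. So for $|\alpha|>\lambda$,
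\begin{equation}\label{eq:transport}
\partial^\alpha\psi_W(\xi)=\int_0^1r^{\lambda(\alpha)-\lambda-1}(\partial^\alpha\psi_{WB})(r\xi_1,r^2\xi_2,\dots,r^d\xi_d)\,\dint r .
\end{equation}
In particular, on the cube $[-T,T]^d$, the supremum of $|\partial^\alpha\psi_W|$ is at most that of $|\partial^\alpha\psi_{WB}|$.

\smallskip\noindent
\underline{Step 2: expansion of $B$.} For $j\ge1$, Taylor's formula gives
\[
B(\xi)=\sum_{2\le|\beta|\le j+1}\xi^\beta B_\beta+R(\xi).
\]
The quadratic part is $\E\Gamma_{\L}(G,G)-\Gamma_{\L}(G,G)$. Let $l=|\beta|$ and $g=\max(1,l-2)$, so that $g\le j$ and $l\le3g$. The polynomial $B_\beta$ has degree at most $ld$ and order at most $l(d-1)+1$. By \eqref{eq:jumps} and \eqref{eq:GL},
\[
\|B_\beta\|_4\le Cv^g,\qquad\|\partial^\alpha R(\xi)\|_2\le C_\alpha v^j(1+T)^{j+2}\quad\text{on }[-T,T]^d .
\]

\smallskip\noindent
\underline{Step 3: induction.} Let $W\in\PP_D$ have order at most $n$. We claim that
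\begin{equation}\label{eq:claim}
\sup_{[-T,T]^d}|\partial^\alpha\psi_W|\le C_{D,j,\alpha}\|W\|_2\,v^j(1+T)^{|\alpha|+3j}e^{T^2/2}
\end{equation}
if $j=0$, or if $j\ge1$ and $|\alpha|>n+(3d+1)(j-1)$. The case $j=0$ follows from H\"older's inequality, since $\sum_p\sigma_p^2=1$.

Let $j\ge1$. We may assume that $W$ is a single Hoeffding component, so that \eqref{eq:transport} applies. The contribution of $R$ satisfies \eqref{eq:claim} because $j+2\le3j$. By Leibniz's rule, the term $\xi^\beta\psi_{WB_\beta}$ contributes derivatives $\partial^{\alpha'}\psi_{WB_\beta}$ with $|\alpha|-l\le|\alpha'|\le|\alpha|$, multiplied by at most $C(1+T)^l$. Since $ld+1\le(3d+1)g$,
\[
|\alpha'|>n+l(d-1)+1+(3d+1)(j-g-1).
\]
So the claim for $j-g$ applies to $WB_\beta$. As $\|WB_\beta\|_2\le Cv^g\|W\|_2$ and $l\le3g$, this proves \eqref{eq:claim}.

\smallskip
Take $W=1$ and $j=m+1$. The function $\psi_1(t,\dots,t)=e^{t^2/2}\E e^{\ii tF}$ has $k$-th derivative $\ii^k\E H_k(F)$ at $0$. Its Taylor polynomial of degree $M$ is $e^{t^2/2}\widehat\gam_{F,M}(t)$. Both assertions now follow from \eqref{eq:claim}, since $2(M+1)+3(m+1)\le(6d+5)(m+1)$.
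\end{proof}

\section{An inverse theorem}\label{sec:inverse}

\subsection{Gaussian bias}

Let $s\ge2$. We identify tensors with $s$-linear forms and give them the Euclidean norm. For independent standard Gaussian vectors $G_1,\dots,G_s$, set
\[
\bias(S)=\E e^{\ii S(G_1,\dots,G_s)}=\E\exp\bigl(-\tfrac12|S(\cdot,G_2,\dots,G_s)|^2\bigr).
\]
For matrices $g=(g_1,\dots,g_s)$, let $(S\circ g)(x_1,\dots,x_s)=S(g_1x_1,\dots,g_sx_s)$. The second formula for the bias can be written in any slot. Changing one slot at a time, we get
\begin{equation}\label{eq:mono}
\bias(S\circ g)\ge\bias(S)\qquad\text{if }\|g_l\|_{\rm op}\le1\text{ for all }l.
\end{equation}

\begin{lemma}\label{lem:variety}
Let $h\ge3$. There are a cone $\VV\subset(\R^h)^{\otimes s}$, a nonzero polynomial $\Phi$ vanishing on $\VV$, and a constant $C$ such that, for all $S\in(\R^h)^{\otimes s}$,
\[
\dist(S,\VV)\le C\bias(S)^{-2^{s-1}/(h-2)} .
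\]
\end{lemma}

\begin{proof}
Let $\VV$ be the set of forms that vanish on $\R^h\times\Pi_2\times\dots\times\Pi_s$ for some two-dimensional subspaces $\Pi_l$. It is semialgebraic, of dimension at most
\[
h^s-2^{s-1}h+2(h-2)(s-1)<h^s.
\]
So it lies in the zero set of a nonzero polynomial.

Let $A_2,\dots,A_s$ be independent standard Gaussian $h\times2$ matrices, with least singular values $\rho_l$. The restriction of $S$ to $\R^h\times\operatorname{Im}A_2\times\dots\times\operatorname{Im}A_s$ has norm at least $\dist(S,\VV)$. By \eqref{eq:box},
\[
\bias(S)^{2^{s-1}}\le\E e^{-\frac12\|S\circ(\mathrm{Id},A_2,\dots,A_s)\|^2}\le\E e^{-\frac12\dist(S,\VV)^2\prod_l\rho_l^2}\le C\dist(S,\VV)^{-(h-2)}\prod_l\E\rho_l^{-(h-2)}.
\]
The last expectations are finite. Indeed, $\rho_l^{-2}$ is at most the sum of the inverse squared distances of each column of $A_l$ to the line spanned by the other, and these distances have the $\chi_{h-1}$ law.
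\end{proof}

\subsection{Polynomials with a large characteristic function}

Let $P$ be a polynomial in $(x_i)_{i\in\Omega}$ of degree at most $d$ and order at most $s$. Let $a=(a_1,\dots,a_s)$ range over tuples of positive integers with $|a|\le d$. For $y\in\Omega^s$ write $x_y^a=x_{y_1}^{a_1}\cdots x_{y_s}^{a_s}$. Let $T^a(y)$ be the coefficient of $x_y^a$ in $P$ if the entries of $y$ are distinct, and $0$ otherwise. The monomials of order $s$ in $P$ then add up to $\frac1{s!}\sum_a\sum_yT^a(y)x_y^a$.

\begin{proposition}\label{prop:inverse}
Assume $\Cr d$, and let $2\le s\le d$ and $K\ge1$. There are $r,K_1,C,N_0$, depending only on $\mu,d,K$, with the following property. Suppose that $|\Omega|\ge N\ge N_0$, that $|T^a|\le N^K$ for all $a$, and that $|\E e^{\ii P(X)}|\ge N^{-K}$. Then for each $a$ there is a function
\[
\widetilde T^a(y)=\sum_{j=1}^ru_j\bigl((y_l)_{l\in J_j}\bigr)\,u_j'\bigl((y_l)_{l\notin J_j}\bigr),\qquad\emptyset\ne J_j\subsetneq\{1,\dots,s\},\quad|u_j|,|u_j'|\le N^{K_1},
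\]
such that $|T^a-\widetilde T^a|\le CN^{-1/40}$ outside a proportion $N^{-1/40}$ of $\Omega^s$.
\end{proposition}

\begin{proof}
Fix $a$ and write $T=T^a$. Put
\[
n'=\lfloor N^{1/3}\rfloor,\qquad n=\lfloor N^{1/10}\rfloor,\qquad\lambda=N^{1/10},\qquad\delta=N^{-1/40}.
\]
For a sequence $V=(w_1,\dots,w_j)$ of elements of $\Omega^s$, let $T_V\in(\R^j)^{\otimes s}$ have entries $T_V(k_1,\dots,k_s)=T(w_{k_1,1},\dots,w_{k_s,s})$. Let $W$ be a sequence of $n$ independent uniform elements of $\Omega^s$.

\smallskip\noindent
\underline{Step 1: passage to Gaussian variables.} Given lists $\mathcal L_1,\dots,\mathcal L_s$ of pairs $(y,\eta)\in\Omega\times\R^d$, define
\[
\Theta=\sum_{a'}\ \sum_{(y_1,\eta_1)\in\mathcal L_1}\cdots\sum_{(y_s,\eta_s)\in\mathcal L_s}T^{a'}(y_1,\dots,y_s)\prod_{l=1}^s\eta_{l,a_l'} .
\]
To begin with, let the lists be independent, each made of $n'$ independent pairs. In each pair $y$ is uniform and $\eta$ is an independent copy of $(X^k-X'^k)_{1\le k\le d}$.

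Given all the indices $y$, the expectation of $e^{\ii\Theta}$ is nonnegative, as one sees by integrating out the first list. With probability at least $1/2$ the $sn'$ indices are distinct. In that case, condition on the other variables and apply \eqref{eq:box} to $e^{\ii P}$ and the $s$ groups of variables. Only the monomials that contain a variable from every group survive, and the right-hand side of \eqref{eq:box} is the conditional expectation of $e^{\ii\Theta}$. Hence $\E e^{\ii\Theta}\ge\frac12N^{-2^sK}$.

For $l=1,\dots,s$ in turn, we replace $\mathcal L_l$ by $n$ independent pairs $(y,\lambda Ge_{a_l})$, with $y$ uniform and $G$ standard Gaussian. Given the other lists, $\Theta=\sum_{(y,\eta)\in\mathcal L_l}\langle\xi(y),\eta\rangle$ for some function $\xi:\Omega\to\R^d$. Outside an event of probability $O(N^{-\infty})$ we have $\max_y|\xi(y)|\le N^{K+2s}$. Let $u$ be the average of $\min(1,|\xi(y)|^2)$ over $\Omega$.

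By \eqref{eq:C}, the conditional expectation of $e^{\ii\Theta}$ before the replacement is at most
\[
\exp(-cN^{-1/60}n'u)\le\exp(-2n\lambda^2u)\le(1-\lambda^2u)_+^n+e^{-n}.
\]
After the replacement it is the $n$-th power of the average of $\exp(-\lambda^2\xi_{a_l}(y)^2/2)$, which is at least $(1-\lambda^2u)_+^n$. So each replacement lowers $\E e^{\ii\Theta}$ by at most $O(N^{-\infty})$, and at the end
\[
\E\bias(\lambda^sT_W)\ge\tfrac14N^{-2^sK}.
\]
Consequently, with probability at least $\beta=\frac18N^{-2^sK}$, we have $\bias(\lambda^sT_W)\ge\beta$. Call such a sequence $W$ \emph{biased}.

\smallskip\noindent
\underline{Step 2: an approximate equation.} Fix an integer $h>2+40\cdot2^{2s-1}K$, and take $\VV$ and $\Phi$ from Lemma \ref{lem:variety}. Let $\mathcal G_j$ be the set of $s$-tuples of $j\times h$ matrices with entries in $[-1,1]$. Let $W$ be biased, let $V$ be an initial segment of $W$ of length $j$, and let $g\in\mathcal G_j$.

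We have $\|g_l\|_{\rm op}\le\sqrt{nh}$. Also $(\lambda/\sqrt{nh})^s\ge N^{1/20}$ for large $N$, because $s\ge2$. Thus \eqref{eq:mono} gives $\bias(N^{1/20}T_V\circ g)\ge\beta$. By Lemma \ref{lem:variety} and the choice of $h$, the distance from $N^{1/20}T_V\circ g$ to the cone $\VV$ is less than $N^{1/40}$. Therefore
\begin{equation}\label{eq:zero}
\text{for every }g\in\mathcal G_j\text{ there is }H\text{ with }\|H\|\le\delta\text{ and }\Phi(T_V\circ g+H)=0 .
\end{equation}

\smallskip\noindent
\underline{Step 3: saturation.} For any sequence $V$ of length $j\le n$, set
\[
\MM(V)=\max\bigl\{|\Phi(T_V\circ g+H)|:\ g\in\mathcal G_j,\ \|H\|\le\delta\bigr\}.
\]
This quantity does not decrease when an element is appended to $V$. Taking $g=0$ for the lower bound, we see that $N^{-K_0}\le\MM(V)\le N^{K_0}$ for a constant $K_0$. Call $V$ \emph{saturated} if $\MM(V,y)\le2\MM(V)$ for all $y\in\Omega^s$ outside a proportion $\delta$.

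If $V$ is not saturated, the average of $\MM(V,y)^{-1}$ over $y$ is at most $(1-\delta/2)\MM(V)^{-1}$. Hence the probability that none of the initial segments of $W$ of lengths $1,\dots,n-1$ is saturated is at most
\[
N^{2K_0}(1-\delta/2)^{n-1}=O(N^{-\infty}).
\]
This is less than $\beta$. So there is a saturated sequence $V$, of length $j<n$, that satisfies \eqref{eq:zero}. We fix it.

\smallskip\noindent
\underline{Step 4: the decomposition.} Choose $g$ for which the maximum $\MM(V)$ is attained. On the ball $\|H\|\le\delta$, the function $|\Phi(T_V\circ g+H)|$ takes the values $\MM(V)$ and $0$. By the mean value theorem, there are a point $S_0=T_V\circ g+H$ with $\|H\|\le\delta$ and a coordinate $\alpha\in\{1,\dots,h\}^s$ such that
\begin{equation}\label{eq:pivot}
|\partial_\alpha\Phi(S_0)|\ge c\,\MM(V)/\delta .
\end{equation}
For $z\in[-1,1]^s$, define $g^z\in\mathcal G_{j+1}$ by appending the row $z_le_{\alpha_l}$ to $g_l$. For $y\in\Omega^s$, multilinearity gives
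\[
T_{(V,y)}\circ g^z+H=S_0+\sum_{\emptyset\ne J\subset\{1,\dots,s\}}\Bigl(\prod_{l\in J}z_l\Bigr)S_J .
\]
Here the tensor $S_J$ depends on $y$ only through $(y_l)_{l\in J}$, its entries are at most $N^Kn^s$ in modulus, and $S_{\{1,\dots,s\}}=T(y)e_\alpha$.

Applying $\Phi$, we obtain a polynomial in $z$ of bounded degree, which is bounded by $\MM(V,y)$ on $[-1,1]^s$. Its coefficient of $z_1\cdots z_s$ is thus at most $C\MM(V,y)$ in modulus. This coefficient equals
\[
\partial_\alpha\Phi(S_0)\,T(y)+\sum_\pi\Phi^{(|\pi|)}(S_0)\bigl[(S_J)_{J\in\pi}\bigr],
\]
where $\pi$ runs over the partitions of $\{1,\dots,s\}$ into at least two parts, and $\Phi^{(k)}$ is the $k$-th differential.

Define $\widetilde T^a(y)$ as the sum over $\pi$, divided by $-\partial_\alpha\Phi(S_0)$. Written in coordinates, it is a sum of boundedly many products of the required form. The factors are bounded by a fixed power of $N$, by \eqref{eq:pivot} and the lower bound on $\MM(V)$. Finally, \eqref{eq:pivot} gives $|T(y)-\widetilde T^a(y)|\le C\delta$ whenever $\MM(V,y)\le2\MM(V)$. Since $V$ is saturated, this concludes the proof.
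\end{proof}

\section{Decay at high frequencies}\label{sec:high}

Throughout this section we assume $\Cr d$. All the estimates are trivial for bounded $N$, so we take $N$ large.

\subsection{Replacing a few variables}

Let $(\nu_i)$ be arbitrary probability measures on $[0,1]$. For a finite set $B$ of indices, consider the signed measure on $\R^B$
\[
\mathfrak m_B=\frac1{|B|}\sum_{i\in B}(\mu-\nu_i)\otimes\mu^{B\setminus\{i\}},
\]
in which $\mu-\nu_i$ acts on the coordinate $i$. The measure $|\mathfrak m_B|$ has mass at most $2$, and under it the coordinates have uniformly bounded moments of each order.

\begin{proposition}\label{prop:replace}
Let $1\le s\le d$ and $K\ge1$. There are $k$ and $C$, depending only on $\mu,d,s,K$, with the following property. Let $B_1,\dots,B_k$ be disjoint blocks of $N$ indices each. Let $P$ be a polynomial in the corresponding variables, of degree at most $d$ and order at most $s$, whose non-constant coefficients are at most $N^K$ in modulus. Then
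\begin{equation}\label{eq:replace}
\Bigl|\int e^{\ii P}\,\dint(\mathfrak m_{B_1}\otimes\dots\otimes\mathfrak m_{B_k})\Bigr|\le CN^{-K}.
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $s$, for all $K$ at once.

\smallskip\noindent
\underline{Step 1: the case $s=1$.} Here $P=\sum_ip_i(x_i)$, and the integral factorizes over the blocks. Let $u_i=\min(1,\|p_i\|)$ and, for a block $B$, let $Y=\sum_{i\in B}u_i^2$. We have $|\int e^{\ii p_i}\,\dint(\mu-\nu_i)|\le Cu_i$. By \eqref{eq:C}, the factor associated with $B$ is at most
\[
\frac CN\sum_{i\in B}u_i\,e^{-cN^{-1/2}(Y-1)}\le CN^{-1/2}\sqrt Y\,e^{-cN^{-1/2}Y}\le CN^{-1/4}.
\]
So $k=4K$ works.

\smallskip
Now let $s\ge2$. The integer $k\ge2$ will be chosen in Step 5. The exponents $K_1,K_2,\dots$ below do not depend on $k$, whereas multiplicative constants and the threshold for $N$ may.

\smallskip\noindent
\underline{Step 2: use of the inverse theorem.} Let $\Omega=\bigcup_jB_j$. We may assume that the left-hand side of \eqref{eq:replace} exceeds $2^kN^{-K}$. Then there are a set $I$ of $k$ indices and values $(x_i)_{i\in I}$ such that the integral of $e^{\ii P}$ in the other variables, against $\mu^{\Omega\setminus I}$, exceeds $N^{-K}$ in modulus. Fixing these values does not alter the coefficients $T^a(y)$ for $y\in(\Omega\setminus I)^s$.

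Apply Proposition \ref{prop:inverse} on $\Omega\setminus I$, and extend the factors $u_j,u_j'$ by zero. We obtain functions $\widetilde T^a$ on $\Omega^s$ such that $|T^a-\widetilde T^a|\le CN^{-1/40}$ for all $a$, outside a set of at most $CN^{s-1/40}$ \emph{exceptional} tuples.

\smallskip\noindent
\underline{Step 3: avoiding the exceptional tuples.} Let $n=\lfloor N^{1/(100s)}\rfloor$, and choose independent uniform subsets $U_j\subset B_j$ of size $n$. Then $\mathfrak m_{B_j}$ is the average of $\mathfrak m_{U_j}\otimes\mu^{B_j\setminus U_j}$.

Split the $k$ blocks into $100K$ groups of equal size. Call a group \emph{clean} if the union $U$ of its sets $U_j$ contains no exceptional tuple with distinct entries. A group fails to be clean with probability at most
\[
CN^{s-1/40}(n/N)^s\le N^{-1/100},
\]
independently of the other groups. So some group is clean, except with probability $N^{-K}$.

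Fix the sets $U_j$ and a clean group, and let $\mathfrak m$ be the product of the measures $\mathfrak m_{U_j}$ of that group. Freeze the variables outside $U$. Up to an error $O(N^{-\infty})$, their values are at most $N$ in modulus. It remains to prove that $|\int e^{\ii P}\dint\mathfrak m|\le CN^{-K}$ for the resulting polynomial $P$ on $\R^U$.

\smallskip\noindent
\underline{Step 4: lowering the order.} By the form of $\widetilde T^a$, we can write
\[
\frac1{s!}\sum_a\sum_{y\in U^s}\widetilde T^a(y)x_y^a=\sum_{j=1}^{r'}A_jA_j',
\]
where $r'$ depends only on $\mu,d,K$, and the polynomials $A_j,A_j'$ have degree at most $d$ and order at most $s-1$. The tuples $y$ with a repeated entry contribute monomials of order at most $s-1$. Therefore, up to a constant,
\[
P=\sum_{j=1}^{r'}A_jA_j'+Q+R,\qquad R=\frac1{s!}\sum_a\ \sum_{y\in U^s\text{ distinct}}(T^a-\widetilde T^a)(y)\,x_y^a ,
\]
where $Q$ also has degree at most $d$ and order at most $s-1$. The coefficients of $A_j,A_j',Q$ are at most $N^{K_2}$.

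Consider the cube $\max_{i\in U}|x_i|\le N^{1/(200d)}$. As the group is clean, on this cube
\[
|R|\le CN^{-1/40}n^sN^{1/200}\le CN^{-1/100}.
\]
So $e^{\ii R}=w+O(N^{-K})$ there, with $w=\sum_{j<100K}(\ii R)^j/j!$. The polynomial $w$ has degree at most $D=100Kd$, and the sum of the moduli of its coefficients is bounded.

On the cube we also have $|A_j|,|A_j'|\le N^{K_3}$. Multiply the function $\exp(\ii\sum_jb_jb_j')$ of $(b,b')\in\R^{2r'}$ by a smooth cutoff at scale $N^{K_3}$, equal to one on the range of $(A,A')$. The Fourier transform of the product is at most $N^{K_4}(1+|\zeta|)^{-2r'-1}$. Truncating the inversion formula at $|\zeta|=N^{K_4+K}$, we get on the cube
\begin{equation}\label{eq:superpose}
e^{\ii P}=\int w\,e^{\ii Q_\zeta}\rho(\dint\zeta)+O(N^{-K}),\qquad Q_\zeta=Q+\sum_j(\zeta_jA_j+\zeta_j'A_j').
\end{equation}
Here $\rho$ is a complex measure of total variation at most $CN^{K_4}$, carried by $\{|\zeta|\le N^{K_4+K}\}$. Outside the cube, both $e^{\ii P}$ and the integral in \eqref{eq:superpose} contribute $O(N^{-\infty})$ when integrated against $|\mathfrak m|$.

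\smallskip\noindent
\underline{Step 5: induction.} Each $Q_\zeta$ has degree at most $d$ and order at most $s-1$. Choose $K_5\ge K_4+K$ so that its coefficients remain at most $N^{K_5}$ after any of its variables are frozen at values in $[-N,N]$. Let $K'=200sK_5$, so that $n^{K'}\ge N^{K_5}$. Let $k'$ be the integer that the induction hypothesis provides for $s-1$ and $K'$. We now choose $k=100K(k'+D)$.

A monomial of $w$ involves at most $D$ of the $k'+D$ sets $U_j$ of the group. Select $k'$ sets that it does not involve, freeze the other variables, and apply the induction hypothesis with blocks of size $n$. Summing over the monomials gives $|\int we^{\ii Q_\zeta}\dint\mathfrak m|\le CN^{-K_5}$, uniformly in $\zeta$. Together with \eqref{eq:superpose}, this proves $|\int e^{\ii P}\dint\mathfrak m|\le CN^{-K}$.
\end{proof}

\subsection{Nearly additive polynomials}

\begin{lemma}\label{lem:additive}
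Let $P=\sum_ip_i(X_i)+R$, with $\deg p_i\le d$ and $R\in\PP_d$. Put $a_i=\|p_i\|^2$ and $A=\sum_ia_i$. If
\[
N\le A\le N^K,\qquad\max_ia_i\le A/N,\qquad\Var R\le A/N,
\]
then $|\E e^{\ii P}|\le CN^{-K}$.
\end{lemma}

\begin{proof}
Call $i$ \emph{good} if $\|D_iR\|_2^2\le2da_i/N$. Since $\sum_i\|D_iR\|_2^2\le dA/N$, the good indices carry at least half of $A$. Hence one of the following two cases occurs.

\smallskip\noindent
\underline{Case 1: the good indices with $a_i\le\sqrt N$ carry at least $A/4$.} Choose a set $S$ of them with $N^{3/4}\le\sum_{i\in S}a_i\le2N^{3/4}$. Then $R'=R-\E_SR$ satisfies
\[
\|R'\|_2^2\le\sum_{i\in S}\|D_iR\|_2^2\le4dN^{-1/4}.
\]
So $\E|e^{\ii R'}-w|\le CN^{-K}$, where $w=\sum_{j<8K}(\ii R')^j/j!$ has degree at most $D=8Kd$ and $\|w\|_2\le C$.

Let $f=\exp(\ii\sum_{i\in S}p_i(X_i))$ and $z_i=\E e^{\ii p_i(X)}$. The rest of the phase does not depend on $(X_i)_{i\in S}$, so $|\E e^{\ii P}|\le\E|\E_S[wf]|+CN^{-K}$. Only the Hoeffding components $f_J$ with $|J|\le D$ contribute to $\E_S[wf]$, and
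\[
\sum_{|J|\le D}\|f_J\|_2^2\le2^D\sum_J2^{-|J|}\|f_J\|_2^2=2^D\prod_{i\in S}\frac{1+|z_i|^2}2 .
\]
By \eqref{eq:C}, $1-|z_i|^2\ge cN^{-1/8}\min(1,a_i)\ge cN^{-5/8}a_i$. The product is thus at most $\exp(-cN^{1/8})$, and the Cauchy--Schwarz inequality settles this case.

\smallskip\noindent
\underline{Case 2: the good indices with $a_i>\sqrt N$ carry at least $A/4$.} There are at least $N/4$ of them. For each one, $[0,1]$ contains an interval of fixed length on which $|p_i'|\ge c\|p_i\|$. Let $\nu_i$ be a translate of a fixed smooth probability density, supported in the interior of that interval.

Among these indices choose $k$ disjoint blocks of size $\lfloor\sqrt N\rfloor$, where $k$ is given by Proposition \ref{prop:replace} for $s=d$ and a large exponent depending on $K$ and $d$. As a polynomial in the variables of the blocks, $P$ has non-constant coefficients that are polynomials in the other variables, of $L^2$ norm at most $CN^{K+d}$. They are therefore all at most $N^{K+d+1}$, except with probability $O(N^{-\infty})$.

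Apply Proposition \ref{prop:replace} conditionally on the other variables, and expand the product of the measures $\mathfrak m_{B_j}$. We get
\[
|\E e^{\ii P}|\le CN^{-K}+2^k\max_I|\E^{I}e^{\ii P}| .
\]
Here $I$ runs over the nonempty sets with at most one index in each block, and under $\E^I$ the variable $X_i$ has law $\nu_i$ for $i\in I$.

Fix $I$ and $i\in I$. As a function of $x_i$, and up to a constant,
\[
P=p_i(x_i)+\sum_{a=1}^d\phi_a(x_i)R_a,\qquad\sum_a\|R_a\|_2^2=\|D_iR\|_2^2\le2d\|p_i\|^2/N .
\]
Fixing at most $k$ variables at values in $[0,1]$ multiplies the $L^2$ norm of an element of $\PP_d$ by at most a constant. So under $\E^I$ we have $|R_a|\le N^{-1/4}\|p_i\|$ for all $a$, except with probability $O(N^{-\infty})$.

On that event, and on the support of $\nu_i$, the derivative of the phase in $x_i$ is at least $c\|p_i\|/2$ in modulus, while all its derivatives are at most $C\|p_i\|$. Since $\|p_i\|\ge N^{1/4}$, repeated integration by parts in $x_i$ gives $\E^Ie^{\ii P}=O(N^{-\infty})$.
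\end{proof}

\subsection{Proof of Theorem \ref{thm:HF}}

For a set $S$ of indices, write
\[
F=\E_SF+\sum_{i\in S}g_i+R,\qquad g_i=\sum_{J\cap S=\{i\}}F_J,\qquad R=\sum_{|J\cap S|\ge2}F_J .
\]
Let $a_i=\E_i[g_i^2]$, which depends only on the variables outside $S$. Let $V_i=\E_i[(D_iF)^2]$, so that $\Gamma(F,F)=\sum_iV_i$.

Put each index in $S$ independently with probability $\theta=N^{-1/2}$. The three quantities
\[
\|R\|_2^2,\qquad\sum_{i\in S}\|D_iF\|_2^2,\qquad\Bigl\|\sum_{i\in S}V_i-\theta\Gamma(F,F)\Bigr\|_2^2
\]
have averages at most $d^2\theta^2$, $d\theta$ and $\theta\sum_i\|V_i\|_2^2\le C\theta/N$ respectively. Fix a set $S$ for which each of them is at most four times its bound. For $i\in S$ we have $D_iF=g_i+D_iR$, hence
\[
\sum_{i\in S}\|V_i-a_i\|_1\le2\sum_{i\in S}\|D_iR\|_2\|D_iF\|_2\le C\theta^{3/2}.
\]
Thus $\|\sum_{i\in S}a_i-\theta\Gamma(F,F)\|_1\le CN^{-3/4}$ and $\|R\|_2^2\le C/N$. Moreover $\sum_{i\in S}\E a_i^q\le C_qN^{1-q}$ for all $q\ge1$.

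By Lemma \ref{lem:hyper}, the inequalities
\[
\tfrac12N^{-5/8}\le\sum_{i\in S}a_i\le N,\qquad\max_{i\in S}a_i\le N^{-7/8},\qquad\E_S[R^2]\le N^{-7/8}
\]
hold outside an event of probability at most $\P(\Gamma(F,F)\le N^{-1/8})+O(N^{-\infty})$. They involve only the variables outside $S$. When they hold, Lemma \ref{lem:additive} applies to $tF$ as a polynomial in $(X_i)_{i\in S}$, with $\frac12N^{1/4}$ in place of $N$ and $16K$ in place of $K$. It gives $|\E_Se^{\ii tF}|\le CN^{-K}$, and the theorem follows. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:TV}}\label{sec:proofs}

\subsection{Bounding the remainder}

Let $F\in\PP_d^\ell$ be normalized and let $M=(3d+1)m$. The total variation norm $\|\gam_{F,M}\|$ is bounded, by Lemma \ref{lem:hyper}. We may thus assume that $v(F)\le v$, where $v$ is smaller than a suitable constant. Put $\kappa=1/(12d+10)$ and $\varepsilon=v^{m+2}$. Let $Z$ be a standard Gaussian vector independent of $F$, and let $\gamma_\varepsilon$ be the law of $\varepsilon Z$.

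\begin{lemma}\label{lem:smooth}
Suppose that, for every $K$,
\begin{equation}\label{eq:H}
|\E e^{\ii\xi\cdot F}|\le C_Kv^K\qquad\text{for }v^{-\kappa}\le|\xi|\le v^{-K}.
\end{equation}
Then $\|\prob_F*\gamma_\varepsilon-\gam_{F,M}\|\le Cv^{m+1}$, and $|\P(F\in A)-\gam_{F,M}(A)|\le Cv^{m+1}$ for all convex sets $A$.
\end{lemma}

\begin{proof}
For $|\theta|=1$ we have $H_k(\theta\cdot x)=\sum_{|\alpha|=k}\binom k\alpha\theta^\alpha H_\alpha(x)$. Hence $\widehat\gam_{F,M}(t\theta)=\widehat\gam_{\theta\cdot F,M}(t)$, and Proposition \ref{prop:low} gives $|\E H_\alpha(F)|\le C_\alpha v^{m+1}$ for $|\alpha|>M$. Let $m'=2(m+1+2\ell)$ and $M'=(3d+1)m'$. Then
\[
\|\gam_{F,M'}*\gamma_\varepsilon-\gam_{F,M}\|\le C\varepsilon+\|\gam_{F,M'}-\gam_{F,M}\|\le Cv^{m+1}.
\]
Consider the Fourier transform of $(\prob_F-\gam_{F,M'})*\gamma_\varepsilon$. For $|\xi|\le v^{-\kappa}$ it is at most $Cv^{m'/2}$, by Proposition \ref{prop:low}. For $v^{-\kappa}\le|\xi|\le v^{-m-3}$ it is $O(v^\infty)$, by \eqref{eq:H}. Beyond that range, the factor $e^{-\varepsilon^2|\xi|^2/2}$ makes its integral $O(v^\infty)$.

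The density of this measure is therefore at most $Cv^{m'/2-\ell}$. Its total variation is at most $Cv^{m'/2-2\ell}=Cv^{m+1}$ in the ball of radius $1/v$, and is $O(v^\infty)$ outside. This proves the first assertion.

Let $\eta=v^{m+1}$. Outside an event of probability $O(v^\infty)$ we have $|\varepsilon Z|<\eta$. So, up to that error, $\P(F\in A)$ lies between the probabilities that $F+\varepsilon Z$ belongs to the inner and to the outer $\eta$-parallel sets of $A$. The measure $|\gam_{F,M}|$ is dominated by a multiple of $\mathcal N(0,2\mathrm{Id})$. This Gaussian law gives mass at most $C\eta$ to the $\eta$-neighborhood of the boundary of any convex set \cite[Section 3]{BR}. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i). For $|\theta|=1$, the polynomial $\Gamma(\theta\cdot F,\theta\cdot F)$ has mean at least $1$ and variance at most $Cv^2$. It thus exceeds $1/2$ except with probability $O(v^\infty)$. Theorem \ref{thm:HF} with $N=v^{-\kappa}$ gives \eqref{eq:H}, and Lemma \ref{lem:smooth} gives (ii). Clearly (ii) implies (iii).

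Assume (iii) and fix $b>0$. Let $p$ be centered, with $\|p\|$ large, and put
\[
n=\lceil\|p\|^b\rceil,\qquad t=\|p\|\sqrt n,\qquad F=t^{-1}\sum_{i\le n}p(X_i).
\]
Then $v(F)=n^{-1/2}$. The distribution functions of $\prob_F$ and $\gam_{F,M}$ differ at $x$ by at most $C\min(n^{-(m+1)/2},x^{-2})$. Integrating by parts,
\[
|\E e^{\ii p(X)}|^n=|\E e^{\ii tF}|\le|\widehat\gam_{F,M}(t)|+Ct\,n^{-(m+1)/4}.
\]
Choose $m$ with $(m+1)/4>1/b+1/2$. The right-hand side is then at most $1/2$ for large $\|p\|$, so that $1-|\E e^{\ii p(X)}|\ge1/(2n)$. By Lemma \ref{lem:C}, this proves (i).
\end{proof}

\subsection{Total variation}

\begin{proof}[Proof of Theorem \ref{thm:TV}]
Doeblin's condition implies $\Cr d$, by van der Corput's lemma. In view of Lemma \ref{lem:smooth}, it suffices to show that $\|\prob_F*\gamma_\varepsilon-\prob_F\|\le Cv^{m+1}$. We use a splitting argument, as in \cite{BC}.

Enlarge the space with Bernoulli variables $\chi_i$ of positive mean, such that the pairs $(X_i,\chi_i)$ are i.i.d.\ and $X_i$ is uniform on an interval $[a,b]$ given $\chi_i=1$. The operators $\E_i$ and $D_i$ now refer to these pairs. With $\omega(x)=(x-a)(b-x)$ and $\partial_i=\partial/\partial X_i$, set
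\[
\widehat\Gamma(G,H)=\sum_i\chi_i\omega(X_i)\partial_iG\,\partial_iH,\qquad\widehat\L G=\sum_i\chi_i\partial_i(\omega(X_i)\partial_iG).
\]
Integration by parts on $[a,b]$ gives $\E\widehat\Gamma(G,H)=-\E[H\widehat\L G]$.

Let $G$ be a polynomial of bounded degree in the pairs. Equivalence of norms in one variable gives $\|\chi_i\partial_iG\|_2+\|\chi_i\partial_i^2G\|_2\le C\|D_iG\|_2$, and the $i$-th term of $\widehat\L G$ is annihilated by $\E_i$. By Lemma \ref{lem:hyper},
\begin{equation}\label{eq:sobolev}
\|\widehat\L G\|_q\le C_q\|G\|_2,\qquad\|\widehat\Gamma(G,G)\|_q\le C_q\|G\|_2^2 .
\end{equation}

Let $F^1,\dots,F^\ell$ be the coordinates of $F$. Consider the matrix $\Sigma=(\widehat\Gamma(F^j,F^k))_{j,k}$, and let $\Sigma_i$ be the contribution of the index $i$ to it. By Lemma \ref{lem:hyper}, the entries of $\sum_iD_i\Sigma_i$ have $L^2$ norm at most $Cv$. Equivalence of norms gives the matrix inequality
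\[
\sum_i\E_i\Sigma_i\ge c\,\bigl(\Gamma(F^j,F^k)\bigr)_{j,k}.
\]
The matrix $(\Gamma(F^j,F^k))_{j,k}$ has mean at least $\mathrm{Id}$, and by polarization its entries have variance at most $Cv^2$. Hence $\P(\det\Sigma\le2c_0)=O(v^\infty)$ for some $c_0>0$.

Let $w\in[0,1]$ be a smooth function of $\det\Sigma$, equal to $0$ below $c_0$ and to $1$ above $2c_0$, and let $Y=w\Sigma^{-1}$. For $f\in C_b^1(\R^\ell)$,
\[
\E[w\,\partial_jf(F)]=\sum_k\E\bigl[Y_{jk}\widehat\Gamma(f(F),F^k)\bigr]=-\sum_k\E\bigl[f(F)\bigl(Y_{jk}\widehat\L F^k+\widehat\Gamma(Y_{jk},F^k)\bigr)\bigr].
\]
The matrix $Y$ is a smooth function of $\Sigma$ whose derivatives have polynomial growth. By the chain rule and \eqref{eq:sobolev}, the right-hand side is at most $C\|f\|_\infty$ in modulus. Applying this to translates of $f$, we get
\[
|\E f(F+\varepsilon Z)-\E f(F)|\le\bigl(C\varepsilon+2\E[1-w]\bigr)\|f\|_\infty\le Cv^{m+1}\|f\|_\infty .\qedhere
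\]
\end{proof}

\section{Refinements and limitations}\label{sec:refine}

We use the moment form of the invariance principle \cite{MOO,NPR}. Expand a normalized $F\in\PP_d$ in products of the $\phi_a(X_i)$, and replace the variables $\phi_a(X_i)$, $a\ge1$, by independent standard Gaussian variables. This gives $\widetilde F=\sum_p\widetilde F_p$, with $\widetilde F_p\in\WW_p$. Each mixed moment of $(F_1,\dots,F_d)$ differs from that of $(\widetilde F_1,\dots,\widetilde F_d)$ by $O(\tau(F)^{1/2})$. Indeed, when the replacement is made at one index $i$, the terms of degree at most two in the $D_iF_p$ are unchanged, and the others are $O(\|D_iF\|_2^3)$.

\subsection{The gauge}

\begin{proof}[Proof of Proposition \ref{prop:gauge}]
We follow the spectral argument of \cite{L}; bounds like the last assertion appear in \cite{DP}. Write $\Gamma_{pq}=\Gamma_{\L}(F_p,F_q)=\frac12(\L+p+q)(F_pF_q)$. Since $F_pF_q$ has order at most $p+q$,
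\begin{equation}\label{eq:spec}
\Var\Gamma_{pq}\le\tfrac{p+q}2\Cov(F_pF_q,\Gamma_{pq}).
\end{equation}
Next, $q\,\E[F_p^2F_q^2]=\frac12\sum_i\E[\Delta_i(F_p^2F_q)\Delta_iF_q]$. Expanding the increment and using the exchangeability of $X_i$ and $X_i'$, we find
\begin{equation}\label{eq:four}
q\,\E[F_p^2F_q^2]=2\E[F_pF_q\Gamma_{pq}]+\E[F_p^2\Gamma_{qq}]-\tfrac14\sum_i\E[(\Delta_iF_p)^2(\Delta_iF_q)^2].
\end{equation}
The last sum is $O(\tau(F))$, by \eqref{eq:jumps}. Write $\kappa_4$ for the fourth cumulant. For $p=q$, \eqref{eq:spec} and \eqref{eq:four} give
\[
\Var\Gamma_{pp}\le C\bigl(|\kappa_4(F_p)|+\tau(F)\bigr).
\]
With \eqref{eq:GL}, this proves the last assertion. For $p\ne q$ they give
\[
\Var\Gamma_{pq}\le C\bigl(|\Cov(F_p^2,F_q^2)|+(\Var\Gamma_{qq})^{1/2}+\tau(F)\bigr).
\]

If $v(F^{(n)})\to0$, then Proposition \ref{prop:low} with $m=0$ gives convergence to $\mathcal N(0,1)$.

Conversely, suppose that $\tau(F^{(n)})\to0$ and $F^{(n)}\to\mathcal N(0,1)$. The moments of $F^{(n)}$, hence those of $\widetilde F^{(n)}$, converge to the Gaussian ones. Each $\widetilde F^{(n)}_p$ is a fixed linear combination of the images of $\widetilde F^{(n)}$ under the Ornstein--Uhlenbeck semigroup at times $1,\dots,d$, and this semigroup contracts $L^q$. So every limit in law of $\widetilde F^{(n)}_p$ has $L^q$ norms $O(\sqrt q)$.

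Such a limit is the law of an element of $\WW_0\oplus\dots\oplus\WW_d$, because the set of these laws is closed \cite[Theorem 1.2]{HMP}. An element of exact degree $k\ge1$ has tails at least $\exp(-Cx^{2/k})$ for large $x$ \cite[Theorem 6.12]{J}, so the limit is Gaussian. For chaos elements, componentwise Gaussian convergence implies joint Gaussian convergence \cite{PT}. Thus $(\widetilde F_1^{(n)},\dots,\widetilde F_d^{(n)})$ has only Gaussian limit points, with independent coordinates. Hence $\kappa_4(F_p^{(n)})\to0$, and $\Cov((F_p^{(n)})^2,(F_q^{(n)})^2)\to0$ for $p\ne q$. The bounds above and \eqref{eq:GL} give $\Lambda(F^{(n)})\to0$.
\end{proof}

\subsection{Homogeneous sums}

\begin{proof}[Proof of Theorem \ref{thm:dJ}]
By Proposition \ref{prop:gauge} we may take $v^2=C(|\kappa_4(F)|+\tau(F))$ in Lemma \ref{lem:smooth}, and it suffices to prove \eqref{eq:H}.

Partition the indices into classes $A_1,\dots,A_d$. Let $F'$ be the part of $F$ formed by the monomials with one variable in each class. Averaging over random partitions, we can arrange that $\Var F'\ge d!/d^d$. Put $Y_i=X_i-X_i'$ and write $F'(Y)=\sum_{i\in A_1}Y_i\xi_i$, where the $\xi_i$ depend on the other classes. By \eqref{eq:box},
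\[
|\E e^{\ii tF}|^{2^d}\le\E e^{\ii tF'(Y)}=\E\prod_{i\in A_1}|\widehat\mu(t\xi_i)|^2 .
\]
Since $\sum_i\E\xi_i^{2q}\le C_qv^{2q-2}$, we have $\max_i|\xi_i|\le v^{1/2}$ except with probability $O(v^\infty)$. Let $\Xi=\sum_i\xi_i^2$. On that event, for $v^{-\kappa}\le|t|\le v^{-K}$, we have $\min(1,t^2\xi_i^2)\ge v^{-2\kappa}\xi_i^2$. So \eqref{eq:C}, in degree one, bounds the product by $\exp(-cv^{-\kappa}\Xi)$. As $\E\Xi\ge c$, it remains to show that $\Var\Xi\le Cv$; Lemma \ref{lem:hyper} then gives \eqref{eq:H}.

Conditioning on the $\xi_i$ gives $\kappa_4(F'(Y))=12\Var\Xi+O(v^2)$. The invariance principle gives
\[
\kappa_4(F'(Y))=4^d\kappa_4(\widetilde F')+O(v),\qquad\kappa_4(\widetilde F)=O(v).
\]
For an element of $\WW_d$ with symmetric kernel $f$, the fourth cumulant is comparable to $\sum_{r=1}^{d-1}\|f\otimes_rf\|^2$ \cite[Lemma 5.2.4]{NP}. Moreover $\|f\otimes_rf\|^{1/2}$ is the Schatten $4$-norm of $f$, viewed as a matrix indexed by $r$-tuples and $(d-r)$-tuples. The corresponding matrix for $F'$ is a sum of $d!$ submatrices of the one for $F$, extended by zero. Therefore $\kappa_4(\widetilde F')\le C\kappa_4(\widetilde F)$, and $\Var\Xi\le Cv$.
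\end{proof}

\subsection{Examples}

\begin{corollary}
Assume $\Cr2$, $\E X=0$ and $\E X^2=1$. Let $A$ be a symmetric matrix, and suppose that $F=\sum_{i,j}a_{ij}X_iX_j-\operatorname{tr}A+\sum_ib_iX_i$ has unit variance. Then
\[
\sup_x\bigl|\P(F\le x)-\gam_{F,7m}((-\infty,x])\bigr|\le C(\mu,m)\bigl(\|A\|_{\rm op}+\|b\|_\infty\bigr)^{m+1}.
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:C}, $\|A\|_{\rm HS}+|b|\le C$. Let $A_0$ be the off-diagonal part of $A$, so that $\|A_0\|_{\rm op}\le2\|A\|_{\rm op}$, and let $\mathbf X=(X_i)_i$. Then $\Gamma(F_1,F_1)$ is constant, and
\[
\Gamma(F_1,F_2)=2\sum_i(b_i+a_{ii}\E X^3)(A_0\mathbf X)_i,\qquad\Gamma(F_2,F_2)=4|A_0\mathbf X|^2 .
\]
Both have variance at most $C\|A\|_{\rm op}^2$. Since also $\tau(F)\le C(\|A\|_{\rm op}^2+\|b\|_\infty^2)$, Theorem \ref{thm:main} applies.
\end{proof}

\begin{example}\label{ex:C}
(a) If $\mu$ has an absolutely continuous component, then $\Cr d$ holds for every $d$. This follows from van der Corput's lemma, after approximating the density in $L^1$ by step functions.

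(b) Let $X=\sum_j2\epsilon_j3^{-j}$, with independent fair digits $\epsilon_j\in\{0,1\}$. Since $\mu$ has no atoms, compactness gives $\P(|p'(X)|\ge c\|p\|)\ge1/2$ whenever $\deg p\le d$. For large $\|p\|$, choose $j$ such that $3^{-j}\|p\|\in[\eta,3\eta)$, with $\eta$ a small constant. On the above event, flipping $\epsilon_j$ changes $p(X)$ by an amount whose modulus lies in $[c\eta,1]$. Hence $|\E e^{\ii p(X)}|\le1-c'$, and $\Cr d$ holds for every $d$.

(c) Let $X$ be the square root of a Poisson variable. Then $\Cr2$ fails, since $X^2$ is an integer. However, $\Cr1$ holds. Indeed, $X$ has atoms at $0$, at $1$ and at the square roots of the first $k$ primes. By Schmidt's theorem \cite{S}, for every integer $q\ge1$, one of these square roots multiplied by $q$ is at distance at least $c_kq^{-2/k}$ from the integers. This gives $1-|\E e^{\ii tX}|\ge c_k'|t|^{-4/k}$ for large $|t|$, with $k$ arbitrary. For this discrete law, linear forms and centered homogeneous sums have expansions of every order, but general quadratic polynomials do not.
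\end{example}

\begin{remark}
Every element of $\WW_p$ is an $L^2$ limit of homogeneous sums in Gaussian variables with vanishing influences. Passing to the limit in Theorem \ref{thm:TV}, we get
\[
\dTV(\prob_F,\gam_{F,(3d+1)m})\le C\sup_{|\theta|=1}\Lambda(\theta\cdot F)^{\frac{m+1}2}
\]
for normalized vectors with entries in $\WW_1\oplus\dots\oplus\WW_d$. So the multivariate expansion does not need the smoother test functions anticipated in \cite{M}.

For scalar Gaussian polynomials, \eqref{eq:M} remains more precise: it uses a smaller truncation degree, and its last factor can be smaller than $\Lambda(F)^{1/2}$. We have not optimized $M$, the constants or the moment assumptions.
\end{remark}

\end{document}
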